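\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathbb M}
\newcommand{\Ha}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\newcommand{\VV}{\boldsymbol\theta}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Per}{Per}

\title{H\"older continuity of the gradient for Bingham-type\\ variational inequalities of the second kind}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the variational inequality of the second kind associated with $-\Delta_pu-g\Delta_1u=f$, which models the pipe flow of yield-stress fluids and faceted crystal surfaces. Its solutions are known to be continuously differentiable, but the available H\"older exponents degenerate as the gradient tends to zero. We prove that the gradient is H\"older continuous in every dimension, for every $1<p<\infty$ and every $f\in L^q$ with $q>n$. Under the no-slip condition, the result holds up to the boundary. The proof starts from a penalized dual formulation, which is pulled back covariantly from thin cylinders aligned with the level sets. The resulting estimates and the distributed shape derivative of the energy are stable with respect to both the penalization and the aspect ratio. As a consequence, the rigid zones are bounded by $C^{1,\beta}$ hypersurfaces in dimensions up to seven.
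\end{abstract}

\noindent\textbf{Key words.} variational inequality of the second kind, Bingham fluid, $(1,p)$-Laplacian, gradient regularity, distributed shape derivative, yield surface.

\smallskip
\noindent\textbf{AMS subject classifications.} 35B65, 35J87, 35J92, 76A05.

\section{Introduction}
Materials such as drilling mud and fresh concrete flow only where the stress exceeds a threshold. In a pipe they develop rigid zones, in which the velocity is constant, next to sheared zones. The mathematical study of these flows goes back to Mosolov and Miasnikov \cite{MM} and to Duvaut and Lions \cite{DL}. Energies of the same form describe the facets of a crystal below its roughening temperature \cite{Spohn}. In both cases uniform ellipticity is lost at the edge of the flat region. This raises two questions: how fast does the gradient vanish there, and how smooth is the edge?

To state the problem, let $\Omega\subset\R^n$ be bounded and open, $1<p<\infty$ and $g>0$. We consider functions $u\in W^{1,p}(\Omega)$ such that, for all $v\in u+W^{1,p}_0(\Omega)$,
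\begin{equation}\tag{VI}\label{VI}
\int_\Omega|\nabla u|^{p-2}\nabla u\cdot\nabla(v-u)\,dx+g\int_\Omega\big(|\nabla v|-|\nabla u|\big)\,dx\ge\int_\Omega f(v-u)\,dx .
\end{equation}
Bingham fluids correspond to $p=2$, Herschel--Bulkley fluids to general $p$, and crystal surfaces to $p=3$. The precise hypotheses are listed in Assumption~\ref{ass}.

For $p=2$, Brezis \cite{Brezis} proved $H^2$-regularity, and Fuchs and Seregin \cite{FS} developed a regularity theory for Bingham fluids. Local Lipschitz bounds for \eqref{VI} are found in \cite{BM,Ts1}. Giga and Tsubouchi \cite{GT} showed that convex solutions are of class $C^1$. The strongest result known to us is due to Tsubouchi \cite{Ts2,Ts3}: every solution is of class $C^1$ in $\Omega$ if $f\in L^q$ with $q>n$. It rests on H\"older estimates for truncations of the gradient at a level $m>0$. The ellipticity ratio at that level is of order $m^{1-p}$, and the H\"older exponents degenerate as $m\to0$. Whether $\nabla u$ itself is H\"older continuous has, as far as we know, remained open in every dimension $n\ge2$, even for $p=2$ and constant $f$.

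This paper gives an affirmative answer (Theorem~\ref{main}) and deduces the regularity of the yield surfaces (Theorem~\ref{yield}). Normalize $g=1$. Where $|\nabla u|$ is comparable to a small number $M$, diffusion across the level sets is weaker than diffusion along them by the factor $M^{p-1}$. The equation is therefore uniformly elliptic on cylinders of aspect ratio $\delta\approx M^{(p-1)/2}$, provided that the level sets have slope at most $\delta$. On such cylinders we obtain a decay alternative with constants independent of $M$ (Theorem~\ref{alt}). The main difficulty is to produce this slope bound and to improve it as $M$ decreases. We show that a nearly maximal gradient forces the level sets to be flat (Lemmas~\ref{nearmax} and \ref{rigid}), that flat level sets are Lipschitz graphs (Lemma~\ref{cone}), and that their slope can be halved as long as it is much larger than $M^{(p-1)/2}$ (Lemma~\ref{tilt}).

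Our penalization of the nonsmooth term follows the work of Laurain, Winckler and Yousept \cite{LWY} on the design of superconductors. They replace a variational inequality of the second kind by a penalized dual formulation in the spirit of \cite{DLR}, transport it by the covariant transformation, and obtain a shape derivative in tensor form that is bounded independently of the penalization. The last two steps resemble our rescaling of thin cylinders, which becomes singular as $M\to0$, and our shape derivative. Since our functional is the energy itself, no adjoint state is needed.

Several other ideas are borrowed. The combination of a weak Harnack inequality with a small perturbation theorem \cite{Savin} appears in \cite{CF,IJS}. Intrinsic scaling is due to DiBenedetto \cite{DiB}; see \cite{CMP} for its use in a related planar problem. Moser iteration on the graph of a solution goes back to \cite{BDM,LU}. The passage from flatness to monotonicity in a cone is modelled on \cite{Caf}, and we carry it out by the doubling method of Ishii and Lions \cite{IL}.

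\section{Preliminaries}
We write $x=(x',x_n)$ and denote by $B_r\subset\R^n$ and $B_r'\subset\R^{n-1}$ the balls centred at the origin. Given a unit vector $e$ and $\delta\in(0,1]$, we put $\xi^\perp=\xi-(\xi\cdot e)e$ and
\[
Q(r,\delta,e)=\{x:\ |x^\perp|<r,\ |x\cdot e|<\delta r\},\qquad Q_r=Q(r,1,e_n).
\]
Thus $B_{\delta r}\subset Q(r,\delta,e)\subset B_{2r}$. Unless stated otherwise, constants depend only on $n$ and $p$.

\begin{assumption}[Data]\label{ass}\leavevmode
\begin{itemize}
\item[(A1)] $n\ge2$, $1<p<\infty$, $g>0$, and $\Omega\subset\R^n$ is bounded and open.
\item[(A2)] $f\in L^q(\Omega)$ for some $q\in(n,\infty]$.
\item[(A3)] (For boundary regularity only.) $\partial\Omega$ is of class $C^{1,1}$ and $u\in W_0^{1,p}(\Omega)$.
\end{itemize}
\end{assumption}

The following two results are proved in Section~\ref{sec:holder}.

\begin{theorem}\label{main}
Let \textup{(A1)} and \textup{(A2)} hold. There is $\alpha=\alpha(n,p,q)>0$ such that every solution of \eqref{VI} belongs to $C^{1,\alpha}_{\rm loc}(\Omega)$. If \textup{(A3)} holds as well, then $u\in C^{1,\alpha}(\overline\Omega)$.
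\end{theorem}

\begin{theorem}\label{yield}
Let \textup{(A1)} and \textup{(A2)} hold. There is $\beta=\beta(n,p,q)>0$ such that, for every solution $u$ and every $t\in\R$, the sets $\Omega\cap\partial\{u>t\}$ and $\Omega\cap\partial\{u<t\}$ are $C^{1,\beta}$ hypersurfaces outside a relatively closed set of Hausdorff dimension at most $n-8$. The exceptional set is empty if $n\le7$.
\end{theorem}

A rigid zone is a component of the interior of some set $\{u=t\}$. Its boundary in $\Omega$ is contained in the union of the two sets in Theorem~\ref{yield}.

Dividing $u$ by $g^{1/(p-1)}$ and $f$ by $g$, we assume from now on that $g=1$. Let $F(\xi)=|\xi|+|\xi|^p/p$. By \eqref{VI} and the uniform convexity of $|\xi|^p$, every $v\in u+W_0^{1,p}(\Omega)$ satisfies
\begin{equation}\label{convex}
\int_\Omega F(\nabla v)-F(\nabla u)-f(v-u)\,dx\ge c\int_\Omega(|\nabla u|+|\nabla v|)^{p-2}|\nabla(v-u)|^2dx .
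\end{equation}
For $\xi\ne0$ we write $\rho=|\xi|$, $\tau=\xi/\rho$ and $P=I-\tau\otimes\tau$. The same letters are used for $\xi=\nabla u(x)$. We have
\begin{equation}\label{A}
A(\xi):=D^2F(\xi)=\frac{1+\rho^{p-1}}{\rho}\big(P+\kappa(\rho)\,\tau\otimes\tau\big),\qquad \kappa(\rho)=\frac{(p-1)\rho^{p-1}}{1+\rho^{p-1}},
\end{equation}
and $0<\rho\kappa'(\rho)\le(p-1)\kappa(\rho)$. A solution with $f=0$ is called \emph{homogeneous}. This class is invariant under rigid motions, addition of constants, $u\mapsto-u$ and $u\mapsto u(r\,\cdot)/r$. Whenever $M$ denotes a bound for $|\nabla u|$, we abbreviate $\mu=M^{p-1}$.

Besides the local maximum estimate and the weak Harnack inequality for uniformly elliptic equations in divergence form \cite[Chapter 4]{HL}, we use the following known results. The first is a special case of \cite[Theorem 1.1]{Savin}.

\begin{theorem}[Small perturbations]\label{savin}
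Let $b$ map $\R^n$ into the nonnegative symmetric matrices, with $\|b\|_{C^2(B_{1/4})}\le K$ and $b\ge K^{-1}I$ on $B_{1/4}$. There is $\eps_S=\eps_S(n,K)>0$ such that every $V\in C^2(B_1)$ with $\tr(b(\nabla V)D^2V)=0$ and $|V|\le\eps_S$ satisfies $|\nabla V|\le\frac14$ and $|D^2V|\le C(n)$ in $B_{1/2}$.
\end{theorem}

\begin{theorem}[Michael and Simon \cite{MS}]\label{ms}
Let $\Gamma\subset\R^{n+1}$ be a smooth hypersurface with mean curvature $H$. Every compactly supported Lipschitz function $\varphi\ge0$ on $\Gamma$ satisfies
\[
\|\varphi\|_{L^{n/(n-1)}(\Gamma)}\le C(n)\int_\Gamma\big(|\nabla_\Gamma\varphi|+|H|\varphi\big)\,d\Ha^n .
\]
\end{theorem}

\begin{theorem}[Minimal sets]\label{minimal}\leavevmode
\begin{itemize}
\item[\rm(i)] Let $\eps_j\to0$, and suppose that $\Per(E_j,B)\le(1+\eps_j)\Per(E,B)$ for all balls $B\Subset B_j$ and all $E$ with $E\triangle E_j\Subset B$. Then a subsequence of $E_j$ converges in $L^1_{\rm loc}$ to a local perimeter minimizer in $\R^n$, and the perimeter measures converge weakly$^*$ \cite{Tam}, \cite[Chapter 21]{Maggi}.
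\item[\rm(ii)] Let $E$ be a local perimeter minimizer in $\R^n$ such that neither $E$ nor its complement is null. If $E$ contains a half-space or is contained in one, then $E$ is a half-space \cite[Theorem 17.4]{Giusti}.
\item[\rm(iii)] For $E$ as in the first sentence of \textup{(ii)}, the reduced boundary $\partial^*E$ is a connected real-analytic hypersurface \cite{BG,Giusti}.
\end{itemize}
\end{theorem}

\section{Penalized dual formulation}
Fix a smooth convex function $m$ on $[0,\infty)$ with $m=1$ on $[0,\frac12]$ and $m(s)=s$ for $s\ge2$. For $\gamma\ge2$ define
\[
m_\gamma(\xi)=\frac{m(\gamma|\xi|)}{\gamma},\qquad \Lambda_\gamma(\xi)=\frac{\xi}{m_\gamma(\xi)},\qquad \Sigma_\gamma=(1+m_\gamma^{p-1})\Lambda_\gamma .
\]
Then $|\Lambda_\gamma|\le1$, and $\Sigma_\gamma=DF_\gamma$ for a smooth radial function with $F_\gamma(0)=0$. The eigenvalues of $A_\gamma=D\Sigma_\gamma$ are
\[
m_\gamma^{-1}+m_\gamma^{p-2}\quad\text{and}\quad (1-b)\,m_\gamma^{-1}+\big(1+(p-2)b\big)m_\gamma^{p-2},\qquad b=\frac{sm'(s)}{m(s)}\Big|_{s=\gamma|\xi|}\in[0,1].
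\]
So $A_\gamma$ is positive definite. Moreover,
\begin{equation}\label{exact}
\Sigma_\gamma=DF\ \text{ and }\ A_\gamma=A\ \text{ on }\{|\xi|\ge2/\gamma\},\qquad |F_\gamma-F|\le C/\gamma\ \text{ on }\R^n .
\end{equation}
Given a solution $u$ of \eqref{VI}, let $u^\gamma$ minimize $\int_\Omega F_\gamma(\nabla v)-fv\,dx$ over $u+W_0^{1,p}(\Omega)$. Equivalently,
\begin{equation}\tag{VI$_\gamma$}\label{VIg}
\int_\Omega\big(1+m_\gamma(\nabla u^\gamma)^{p-1}\big)\lambda^\gamma\cdot\nabla\varphi\,dx=\int_\Omega f\varphi\,dx\quad\forall\varphi\in W_0^{1,p}(\Omega),\qquad\lambda^\gamma=\Lambda_\gamma(\nabla u^\gamma).
\end{equation}
The next two lemmas collect standard consequences.

\begin{lemma}\label{pen}
As $\gamma\to\infty$, $u^\gamma\to u$ in $W^{1,p}(\Omega)$. There is a vector field $\sigma$ such that
\begin{equation}\label{flux}
-\Div\sigma=f,\qquad|\sigma|\le1+|\nabla u|^{p-1},\qquad\sigma\cdot\nabla u=|\nabla u|+|\nabla u|^p .
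\end{equation}
If $f=0$, then $u^\gamma$ is smooth, $u^\gamma\to u$ locally uniformly, and both $w=u^\gamma$ and $w=u$ satisfy
\begin{equation}\label{lip}
\|\nabla w\|_{L^\infty(B_{R/2}(x))}^p\le C\Big(1+R^{-n}\int_{B_R(x)}|\nabla w|^p\Big)\qquad\text{whenever }B_R(x)\subset\Omega .
\end{equation}
\end{lemma}

\begin{proof}
The family $u^\gamma$ is bounded in $W^{1,p}$. By \eqref{exact} and minimality, the left-hand side of \eqref{convex} with $v=u^\gamma$ is $O(1/\gamma)$. This gives strong convergence. Let $\lambda$ be a weak$^*$ limit point of $\lambda^\gamma$. Since $\Lambda_\gamma(\xi)\cdot\xi\ge|\xi|-2/\gamma$, the field $\sigma=\lambda+|\nabla u|^{p-2}\nabla u$ satisfies \eqref{flux}.

Let $f=0$. For fixed $\gamma$, the matrix $A_\gamma(\xi)$ is comparable to $(1+|\xi|)^{p-2}I$, so $u^\gamma$ is smooth \cite[Chapters 8 and 10]{Giusti2}. Differentiating \eqref{VIg} gives
\begin{equation}\label{lin}
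\Div\big(A_\gamma(\nabla u^\gamma)\nabla\partial_\nu u^\gamma\big)=0\qquad\text{for all }\nu\in\R^n .
\end{equation}
Every convex function of $\nabla u^\gamma$ is a subsolution of this equation, in particular $(|\nabla u^\gamma|^2-1)_+$. Hence $(|\nabla u^\gamma|^p-1)_+$ is a subsolution for the matrix $|\nabla u^\gamma|^{2-p}A(\nabla u^\gamma)$. On $\{|\nabla u^\gamma|>1\}$, this matrix is elliptic with constants depending only on $p$. The local maximum estimate yields \eqref{lip} for $u^\gamma$, and the remaining claims follow by letting $\gamma\to\infty$.
\end{proof}

\begin{lemma}\label{sub}
Let $u$ be a homogeneous solution, $|\nu|=1$ and $k>0$. Then $v=(\partial_\nu u-k)_+$ belongs to $H^1_{\rm loc}(\Omega)$, and
\[
\int_{\{v>0\}}A(\nabla u)\nabla v\cdot\nabla\varphi\,dx\le0\qquad\text{for all }0\le\varphi\in C_c^\infty(\Omega).
\]
\end{lemma}

\begin{proof}
On a given compact subset of $\Omega$ we have $|\nabla u^\gamma|\le L$ for all $\gamma$. Choose a continuous, bounded, uniformly elliptic $\tilde A$ with $\tilde A=A$ on $\{k\le|\xi|\le L\}$. For $\gamma\ge2/k$, \eqref{exact} and \eqref{lin} show that $v^\gamma=(\partial_\nu u^\gamma-k)_+$ is a subsolution for $\tilde A(\nabla u^\gamma)$. By Caccioppoli's inequality, $v^\gamma\rightharpoonup v$ in $H^1_{\rm loc}$. Since $\tilde A(\nabla u^\gamma)\to\tilde A(\nabla u)$ boundedly and in measure, we may pass to the limit.
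\end{proof}

\section{Shape sensitivity analysis}
Throughout this section, $u$ is a homogeneous solution.

\subsection{Distributed shape derivative}
In the shape derivative of the energy, the dual variable is multiplied by the gradient. The rigid zones therefore drop out in the limit $\gamma\to\infty$.

\begin{lemma}\label{shape}
Let $S=(\rho+\rho^p/p)I-(\rho+\rho^p)\,\tau\otimes\tau$ where $\nabla u\neq0$, and $S=0$ elsewhere. Then $\int_\Omega S:D\VV\,dx=0$ for every compactly supported Lipschitz field $\VV$. In particular,
\begin{equation}\label{shape2}
\int_\Omega\chi(u)(1+\rho^{p-1})\,\tau_n\,\nabla'u\cdot\nabla'\zeta+\frac{p-1}{p}\,\zeta\,\chi'(u)\,\rho^p\,\partial_nu\,dx=0
\end{equation}
for all smooth $\chi$ and $\zeta=\zeta(x')$ such that $\zeta\chi(u)$ has compact support in $\Omega$.
\end{lemma}

\begin{proof}
Let $T_t=\mathrm{id}+t\VV$. The gradient of the competitor $u^\gamma\circ T_t^{-1}$ is the covariant transform $(DT_t^{-\mathsf T}\nabla u^\gamma)\circ T_t^{-1}$. Hence $t\mapsto\int F_\gamma(DT_t^{-\mathsf T}\nabla u^\gamma)\det DT_t\,dx$ is minimal at $t=0$, and
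\[
\int_\Omega\big(F_\gamma(\nabla u^\gamma)I-\nabla u^\gamma\otimes\Sigma_\gamma(\nabla u^\gamma)\big):D\VV\,dx=0 .
\]
By \eqref{exact}, the tensor in parentheses differs by $O(1/\gamma)$ from $S$ evaluated at $\nabla u^\gamma$. Lemma~\ref{pen} gives the first claim. For the second, take $\VV=\zeta\chi(u)e_n$ and use $S\nabla u=-\frac{p-1}p\rho^p\nabla u$.
\end{proof}

\subsection{Covariant pullback from thin cylinders}
Suppose that $|\nabla u|\le M$ in $Q(r,\delta,e)$. After a rotation and a dilation, $e=e_n$ and $r=1$. We put
\begin{equation}\label{U}
U(y)=\frac{u(y',\delta y_n)-u(0)}{\delta M}\quad(y\in Q_1),\qquad T=\operatorname{diag}(\delta,\dots,\delta,1),
\end{equation}
so that $\nabla u=M\,T\nabla U$. For $\eta\ne0$, with $s=|T\eta|$ and $\tau=T\eta/s$, define
\begin{equation}\label{M}
\M(\eta)=\delta^{-2}\,T\big(P+\kappa(Ms)\,\tau\otimes\tau\big)T .
\end{equation}
Up to a constant factor, the pullback of $A$ is $\frac{1+\mu s^{p-1}}{(1+\mu)s}\M$. In particular,
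\begin{equation}\label{nondiv}
\tr\big(\M(\nabla U)D^2U\big)=0
\end{equation}
wherever $U$ is smooth and $\nabla U\ne0$. A direct computation gives
\[
\M(\eta)\zeta\cdot\zeta=\frac{\delta^2\big(|\zeta'|^2|\eta'|^2-(\zeta'\cdot\eta')^2\big)+|\eta_n\zeta'-\zeta_n\eta'|^2}{s^2}+\frac{\kappa(Ms)}{\delta^2}\frac{(T\eta\cdot T\zeta)^2}{s^2}
\]
and $\det\M(\eta)=\kappa(Ms)/\delta^2$. Assume that
\begin{equation}\label{intr}
K^{-1}\le\kappa(M)/\delta^2\le K .
\end{equation}
On the set $\{|\eta|\le3,\ |T\eta|\ge\frac14\}$, the matrix $\M$ and its first two derivatives are then bounded, and $\det\M$ is bounded below. So \emph{$\M$ is uniformly elliptic on this set, with constants depending only on $n,p,K$}. The scalar factor in the pullback of $A$ is also bounded above and below there.

\begin{theorem}[Uniform alternative]\label{alt}
For each $K\ge1$ there are $c,\vartheta\in(0,\frac12)$ and $C$, depending only on $n,p,K$, with the following property. Let $\delta\in(0,1]$ and $M>0$ satisfy \eqref{intr}. Let $u$ be a homogeneous solution in $Q(r,\delta,e)$ with $|\nabla u|\le M$ and $|(\nabla u)^\perp|\le\delta M$. Then at least one of the following holds:
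\begin{itemize}
\item[\rm(a)] $|\nabla u|\le(1-c)M$ in $Q(r/2,\delta,e)$;
\item[\rm(b)] $u$ is smooth in $Q(\vartheta r,\delta,e)$, and there $|\nabla u|\ge M/2$ and $|D^2u|\le CM/(\delta r)$.
\end{itemize}
\end{theorem}

\begin{proof}
We use \eqref{U}, so that $|T\nabla U|\le1$ and $|\nabla U|\le\sqrt2$. If (a) fails, there is a unit vector $\nu$ such that $w=\nu\cdot T\nabla U$ has essential supremum greater than $1-c$ on $Q_{1/2}$. By Lemma~\ref{sub}, $1-\max\{w,\frac12\}$ is a nonnegative supersolution of a uniformly elliptic equation; on $\{w\le\frac12\}$ the coefficients may be replaced by $I$. The weak Harnack inequality gives
\begin{equation}\label{close}
\int_{Q_{1/2}}|T\nabla U-\nu|^2\le2\int_{Q_{1/2}}(1-w)\le Cc .
\end{equation}
Consider a sequence of solutions $u_j$ for which (a) fails with constants $c_j\to0$. It suffices to verify (b) for large $j$ along a subsequence, with $\vartheta$ and $C$ depending only on $n,p,K$. We may assume that $U_j\to U$ uniformly, $\delta_j\to\delta$, $T_j\to T$ and $\nu_j\to\nu$. Then $T\nabla U=\nu$ in $Q_{1/2}$ by \eqref{close}.

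If $\delta>0$, then $U$ is linear in $Q_{1/2}$. If $\delta=0$, then $\nu=\pm e_n$, and we may assume that $\nu=e_n$. In this case $U=y_n+\psi(y')$ with $\psi(0)=0$ and $|\nabla\psi|\le1$. We claim that $\psi$ is harmonic in $B'_{1/8}$. Let $\zeta\in C_c^\infty(B'_{1/8})$ and $\chi\in C_c^\infty(-\frac18,\frac18)$. For large $j$, the function $\zeta\chi(U_j)$ has compact support in $Q_{1/2}$. With $s_j=|T_j\nabla U_j|$, identity \eqref{shape2} becomes
\[
\int_{Q_{1/2}}\chi(U_j)(1+\mu_js_j^{p-1})\frac{\partial_nU_j}{s_j}\nabla'U_j\cdot\nabla'\zeta+\frac{p-1}{p}\frac{\mu_j}{\delta_j^2}\,\zeta\chi'(U_j)\,s_j^p\,\partial_nU_j\,dy=0 .
\]
By \eqref{intr}, $\mu_j\to0$ and $\mu_j/\delta_j^2$ is bounded. By \eqref{close}, $s_j$ and $\partial_nU_j$ tend to $1$ in measure, while $\nabla'U_j\rightharpoonup\nabla\psi$. The second term tends to zero because $\int\chi'(y_n+\psi)\,dy_n=0$. The first tends to $\int\chi\cdot\int\nabla\psi\cdot\nabla\zeta$. This proves the claim.

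In both cases, $\eta_0=\nabla U(0)$ satisfies $|\eta_0|\le\sqrt2$, $|T_j\eta_0|\to1$, and
\[
|U(y)-\eta_0\cdot y|\le C(n)|y|^2\qquad\text{in }B_{1/16}.
\]
For large $j$, the matrices $\M_j(\eta_0+\cdot)$ satisfy the bounds of Theorem~\ref{savin} on $B_{1/4}$, with a constant depending only on $n,p,K$. Let $\eps_S$ be the corresponding threshold, and fix $r_0\le\frac1{16}$ with $C(n)r_0\le\eps_S/2$. For large $j$, and then for all large $\gamma$, the rescaled penalized solution
\[
V(y)=r_0^{-1}U_j^\gamma(r_0y)-\eta_0\cdot y
\]
satisfies $|V|\le\eps_S$ in $B_1$. It is a smooth solution of an equation $\tr(b(\nabla V)D^2V)=0$ with $b\ge0$, and $b=\M_j(\eta_0+\cdot)$ on $B_{1/4}$ by \eqref{exact}. We apply Theorem~\ref{savin} and let $\gamma\to\infty$. This gives $|\nabla U_j-\eta_0|\le\frac14$ and $|D^2U_j|\le C/r_0$ in $B_{r_0/2}$. Smoothness follows from Schauder theory, and (b) holds with $\vartheta=r_0/4$.
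\end{proof}

With $\delta=1$ we recover the theorem of \cite{Ts2} in the homogeneous case.

\begin{corollary}\label{C1}
Homogeneous solutions are of class $C^1$, and they are smooth in $\{\nabla u\neq0\}$.
\end{corollary}

\begin{proof}
Fix a point and a number $m_0>0$. For $\delta=1$ and $M\ge m_0$, condition \eqref{intr} holds with $K=K(m_0,p)$. Starting from \eqref{lip}, we iterate Theorem~\ref{alt} at this point. Either (b) occurs, or $|\nabla u|\le m_0$ in a neighbourhood. If (b) occurs for no $m_0$, then $\nabla u$ vanishes at the point and is continuous there.
\end{proof}

\section{Stability analysis of the level sets}
We write $E_t=\{u>t\}$. The aim of this section is to produce the slope bound required in Theorem~\ref{alt}.

\subsection{Flatness}

\begin{lemma}\label{level}
Let $u\in C^1(\Omega)$ solve \eqref{VI}, and put $a=1+|\nabla u|^{p-1}$. For every $t$, the set $E_t$ has locally finite perimeter, and
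\begin{equation}\label{wmin}
\int_{D\cap\partial^*E_t}a\,d\Ha^{n-1}-\int_{D\cap E_t}f\le\int_{D\cap\partial^*E}a\,d\Ha^{n-1}-\int_{D\cap E}f
\end{equation}
whenever $D$ is open and $E\triangle E_t\Subset D\Subset\Omega$. If $f=0$, $a\le2$ and $B_r(x)\subset\Omega$, then
\begin{equation}\label{dens}
|B_r(x)\cap E_t|\ge cr^n\ \text{ if }x\in\overline{E_t},\qquad|B_r(x)\setminus E_t|\ge cr^n\ \text{ if }x\notin E_t .
\end{equation}
\end{lemma}

\begin{proof}
Let $0\le\zeta\in C_c^\infty(D)$ and $w_k=\min\{1,k(u-t)_+\}$. By \eqref{flux}, $\sigma\cdot\nabla w_k=a|\nabla w_k|$. Testing \eqref{flux} with $\zeta w_k$ and letting $k\to\infty$ gives
\[
\int_{\partial^*E_t}\zeta a\,d\Ha^{n-1}\le\int_{E_t}(f\zeta-\sigma\cdot\nabla\zeta)\,dx .
\]
Testing with $\zeta$ times a mollification of $1_E$, and using $|\sigma|\le a$, gives the opposite inequality for any set $E$ of locally finite perimeter. Choose $\zeta=1$ near $E\triangle E_t$ and subtract to obtain \eqref{wmin}.

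As usual, comparison with $E_t\setminus B_r(x)$ and $E_t\cup B_r(x)$ and the isoperimetric inequality give the respective bound in \eqref{dens}, provided that the set in question has positive measure in every ball around $x$. This is the case for $E_t$ if $x\in\overline{E_t}$, since $E_t$ is open. If $x\notin E_t$, it is the case for the complement of $E_{t+\eps}$, and we let $\eps\downarrow0$.
\end{proof}

Next we show that a nearly maximal gradient at one point forces a definite portion of some level set to have an almost constant normal.

\begin{lemma}\label{nearmax}
There is $a_0>0$ with the following property. Let $\eps\in(0,\frac14)$, $|e|=1$ and $0<M\le1$. Let $u$ be a homogeneous solution in $B_1$ with $|\nabla u|\le M$ and $\partial_eu(0)\ge(1-\eps)M$. Then, for some $t$,
\[
\Ha^{n-1}\big(\{x\in B_1:\ u=t,\ \partial_eu>(1-2\eps)M\}\big)\ge a_0 .
\]
\end{lemma}

\begin{proof}
Assume that $u(0)=0$. Let $\ell=M\sqrt\mu$, and let $\Gamma\subset\R^{n+1}$ be the graph of $u/\ell$ over $D=\{\partial_eu>M/2\}$. It is smooth by Corollary~\ref{C1}. Its area element is $W=(1+\rho^2/\ell^2)^{1/2}\approx\mu^{-1/2}$, and its inverse metric is $P+W^{-2}\tau\otimes\tau$. Since $\kappa(\rho)\approx\mu$ on $D$, formula \eqref{A} gives
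\begin{equation}\label{metric}
|\nabla_\Gamma\varphi|^2\approx M\,A(\nabla u)\nabla\varphi\cdot\nabla\varphi ,
\end{equation}
with constants depending only on $p$. The equation in $D$ reads $\tr(PD^2u)=-\kappa\,\partial_\tau\rho$. The mean curvature of $\Gamma$ therefore satisfies
\[
|H|=\frac{|W^{-2}-\kappa|\,|\partial_\tau\rho|}{\ell W}\le\frac{C\mu|\partial_\tau\rho|}{M}\le\frac{C|\nabla_\Gamma\rho|}{M}.
\]
Being a convex function of $\nabla u$, the function $\rho$ satisfies $\Div(A(\nabla u)\nabla\rho)\ge0$ in $D$. Let $\varphi$ be Lipschitz with compact support in $D$. Testing with $\rho\varphi^2$ and using \eqref{metric} yields $\int_\Gamma H^2\varphi^2\le C\int_\Gamma|\nabla_\Gamma\varphi|^2$. Theorem~\ref{ms}, applied to $\varphi^2$, now gives
\begin{equation}\label{sob}
\|\varphi\|^2_{L^{2n/(n-1)}(\Gamma)}\le C\|\varphi\|_{L^2(\Gamma)}\|\nabla_\Gamma\varphi\|_{L^2(\Gamma)} .
\end{equation}

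Put $v=\big(\partial_eu/M-1+2\eps\big)_+/(2\eps)$. Then $0\le v\le1$, $v(0)\ge\frac12$, and the support of $v$ in $B_1$ lies in $D$. Each power $v^k$ with $k\ge1$ is a subsolution. Let $\mathbf B$ be the unit ball of $\R^{n+1}$. For $\eta\in C_c^\infty(\mathbf B)$, Caccioppoli's inequality and \eqref{metric} give
\[
\int_\Gamma|\nabla_\Gamma(\eta v^k)|^2\le C\int_\Gamma|\nabla\eta|^2v^{2k},
\]
with $C$ independent of $k$. Together with \eqref{sob}, Moser's iteration yields $v(0)^2\le C\int_{\Gamma\cap\mathbf B}v^2$. Since $W\le C|\nabla u|/\ell$ on $D$, the coarea formula shows that
\[
\frac14\le C\,\Ha^n\big(\Gamma\cap\mathbf B\cap\{v>0\}\big)\le\frac C\ell\int_{-\ell}^{\ell}\Ha^{n-1}\big(B_1\cap\{u=t,\ v>0\}\big)\,dt .\qedhere
\]
\end{proof}

\begin{lemma}\label{rigid}
For every $\eps>0$ there is $\eps'\in(0,\frac14)$ with the following property. Let $u$ be a homogeneous solution in $B_{1/\eps'}$ with $|\nabla u|\le\eps'$. Suppose that, for some $t$ and some unit vector $e$, one of the following holds:
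\begin{itemize}
\item[\rm(i)] $0\in\overline{E_t}$ and $E_t\subset\{x\cdot e>-1\}$;
\item[\rm(ii)] the inner normal of $E_t$ is within $\eps'$ of $e$ on a subset of $B_1\cap\partial^*E_t$ of $\Ha^{n-1}$-measure at least $a_0$.
\end{itemize}
Then $u(y)\le u(x)$ for all $x,y\in B_2$ with $(x-y)\cdot e\ge\eps$.
\end{lemma}

\begin{proof}
Otherwise there are counterexamples $u_j,t_j,x_j,y_j$ with $\eps'=1/j$ and a fixed $e$. Choose $t_j'$ with $u_j(x_j)<t_j'<u_j(y_j)$. By \eqref{wmin} and Theorem~\ref{minimal}(i), we may assume that $\{u_j>t_j\}\to E$ and $\{u_j>t_j'\}\to E'$, where $E$ and $E'$ are local perimeter minimizers in $\R^n$. One of them contains the other. We may also assume that $x_j\to x$ and $y_j\to y$.

We claim that $E$ is a half-space with inner normal $e$. In case (i), $E$ is not null by \eqref{dens}, and Theorem~\ref{minimal}(ii) applies. In case (ii), Reshetnyak's continuity theorem shows that the inner normal of $E$ equals $e$ on a set of positive $\Ha^{n-1}$-measure. By Theorem~\ref{minimal}(iii), it equals $e$ everywhere on $\partial^*E$. This proves the claim.

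By \eqref{dens}, $E'$ has positive measure in every ball around $y$, and its complement has positive measure in every ball around $x$. Theorem~\ref{minimal}(ii) shows that $E'$ is also a half-space with inner normal $e$. Hence $y\cdot e\ge x\cdot e$, contradicting $(x-y)\cdot e\ge\eps$.
\end{proof}

\subsection{Improvement of the slope}
We say that $u$ has \emph{slope at most $\delta$} in a cylinder with axis $e$ if $|(\nabla u)^\perp|\le\delta\,\partial_eu$ there. Let $\eps'_1$ be the number given by Lemma~\ref{rigid} for $\eps=1$. Fix $\delta_0>0$ with $\delta_0\le\eps_1'$ and $\delta_0^{2/(p-1)}\le\eps_1'$.

\begin{lemma}\label{cone}
For each $\delta\in(0,\delta_0]$ there is $\eps_\delta>0$ with the following property. Let $u$ be a homogeneous solution in $Q=Q(r,\delta,e)$ with $|\nabla u|\le M$ and $M^{p-1}\le\delta^2$. Suppose that
\begin{equation}\label{epsmon}
u(y)\le u(x)\quad\text{whenever }x,y\in Q\text{ and }(x-y)\cdot e\ge\eps_\delta\,\delta r .
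\end{equation}
Then $u$ has slope at most $\delta$ in $Q(r/2,\delta,e)$. If $u$ is already known to have slope at most $8\delta$ in $Q$, then $\eps_\delta$ may be replaced by a constant $\eps_*>0$ that does not depend on $\delta$.
\end{lemma}

\begin{proof}
We use \eqref{U}. Let $\eps\le\min\{10^{-3},\eps_1'/4\}$ stand for $\eps_\delta$ or $\eps_*$, and let $L=1/\delta$ or $L=8$, respectively. Put $\omega(s)=s-s^{3/2}/4$. On $[0,2]$ we have $\omega(s)\ge s/2$ and $0<\omega'\le1$. Fix $z\in Q_{1/2}$ and set
\[
\Phi(x,y)=y_n-x_n+\omega(|x'-y'|)+|x-z|^2,\qquad x,y\in\overline{Q_{7/8}} .
\]
We shall prove that $\Phi(x,y)<0$ implies $U(y)\le U(x)$. Taking $x=z$ and $y\to z$ then gives $|\nabla'U(z)|\le\partial_nU(z)$, which is the assertion.

Suppose that the implication fails. Let $\phi(s)=-k/s$ for $s<0$. If $k>0$ is small, the function
\[
U(y)-U(x)-\phi(\Phi(x,y))
\]
attains a positive maximum over $\{\Phi<0\}$ at some pair $(x,y)$. Put $d=x_n-y_n$ and $s=|x'-y'|$. Since $U(y)>U(x)$, condition \eqref{epsmon} gives $d<\eps$. Since $\Phi<0$,
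\begin{equation}\label{loc}
d>0,\qquad s\le2d,\qquad|x-z|^2\le d .
\end{equation}
In particular, $x,y\in Q_{5/8}$.

\emph{Step 1: $d\le Ls$.} If $u$ has slope at most $8\delta$, this follows at once from $U(y)>U(x)$. In the other case, suppose that $d>s/\delta$. Let $\bar x,\bar y$ be the points corresponding to $x,y$ in the original variables, and let $\bar d=\delta d$. Then $|\bar x-\bar y|<2\bar d$. By maximality, $U(\tilde y)\le U(y)$ whenever $\tilde y\in Q_{7/8}$ and $\tilde y_n-y_n\le-|\tilde y'-y'|$, because then $\Phi(x,\tilde y)\le\Phi(x,y)$. The ball $B_{\bar d/\eps_1'}(\bar y)$ has radius at most $\delta/4$, so it corresponds to a subset of $Q_{7/8}$. Within this ball,
\[
\{u>u(\bar y)\}\subset\{\xi:\ \xi_n-\bar y_n>-\delta|\xi'-\bar y'|\}\subset\{\xi:\ \xi_n-\bar y_n>-\bar d\}.
\]
Moreover, $\partial_nU(y)=\phi'(\Phi)>0$, so $\bar y$ lies in the closure of $\{u>u(\bar y)\}$. We apply Lemma~\ref{rigid}(i) with $\eps=1$ to $u(\bar y+\bar d\,\cdot)/\bar d$. It gives $u(\bar y)\le u(\bar x)$, a contradiction.

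\emph{Step 2: first-order conditions.} By Step 1, $s>0$. With $v_1=(y'-x')/s$, we have
\[
\nabla U(y)=\phi'q_y,\quad\nabla U(x)=\phi'q_x,\qquad q_y=(\omega'(s)v_1,1),\quad q_x=q_y-2(x-z),
\]
where $\phi'=\phi'(\Phi(x,y))>0$. By \eqref{loc} and Step 1,
\begin{equation}\label{qq}
|q_x-q_y|^2\le4\min\{\eps,Ls\}.
\end{equation}
Both gradients are nonzero, so $U$ is smooth near $x$ and $y$, and \eqref{nondiv} holds at both points.

\emph{Step 3: factorization of $\M$.} Complete $v_1$ to an orthonormal basis $v_1,\dots,v_{n-1}$ of $\R^{n-1}$. For $q\in\{q_x,q_y\}$ put $b=q'/q_n$ and $G=I-\delta^2b\otimes b/(1+\delta^2|b|^2)$. Define
\[
X_i(q)=\big(G^{1/2}v_i,\,-b\cdot G^{1/2}v_i\big)\quad(i<n),\qquad X_n(q)=\frac{\sqrt{\kappa(M\phi'|Tq|)}}{\delta}\,\frac{T^2q}{|Tq|}.
\]
The symmetric matrices $\delta^{-2}TPT$ and $\sum_{i<n}X_i\otimes X_i$ both annihilate $q$ and have upper left block $G$. They are therefore equal, and
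\[
\M(\phi'q)=\sum_{i=1}^nX_i(q)\otimes X_i(q),\qquad q\cdot X_i(q)=0\quad(i<n).
\]
Note that $M\phi'|Tq|$ is the value of $|\nabla u|$ at the corresponding point. Hence $\kappa\le(p-1)\delta^2$ in the definition of $X_n$. Also, $\log\kappa$ is a Lipschitz function of $\log\rho$. It follows that, uniformly in $\delta$,
\[
|X_i(q)|\le C,\qquad|X_i(q_x)-X_i(q_y)|\le C|q_x-q_y|,\qquad\varsigma:=\frac{q_x\cdot X_n(q_x)}{q_y\cdot X_n(q_y)}=1+O(|q_x-q_y|).
\]

\emph{Step 4: second-order conditions.} Let $X_i=X_i(q_x)$ for all $i$, let $Y_1=-\varsigma X_1(q_y)$, and let $Y_i=\varsigma X_i(q_y)$ for $i\ge2$. The derivative of $\Phi$ in the direction $(X_i,Y_i)$ equals $q_y\cdot Y_i-q_x\cdot X_i=0$. So $\phi''$ does not enter the second-order condition in this direction. We sum these conditions over $i$. The terms containing $D^2U$ vanish by \eqref{nondiv}. With $Z_i=Y_i'-X_i'$, we obtain
\[
0\le\sum_{i=1}^n\Big[\omega''(s)(v_1\cdot Z_i)^2+\frac{\omega'(s)}{s}\big(|Z_i|^2-(v_1\cdot Z_i)^2\big)+2|X_i|^2\Big].
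\]
Here $Z_i=O(|q_x-q_y|)$ for $i\ge2$, and
\[
Z_1=-2\big(1+\delta^2\omega'(s)^2\big)^{-1/2}v_1+O(|q_x-q_y|).
\]
For small $\eps$ we thus have $(v_1\cdot Z_1)^2\ge1$, and \eqref{qq} yields
\[
0\le-\tfrac3{16}s^{-1/2}+C(1+L).
\]
Since $s\le2\eps$, this is impossible if $\eps$ is small in terms of $n$, $p$ and $L$.
\end{proof}

\begin{lemma}\label{tilt}
There are $\vartheta_1\in(0,\frac12)$, $\delta_1\in(0,\delta_0]$ and $K_1\ge4$ with the following property. Let $u$ be a homogeneous solution in $Q(r,\delta,e)$ with slope at most $\delta\le\delta_1$. Suppose that $|\nabla u|\le M$ and $K_1M^{p-1}\le\delta^2$. Then there is a unit vector $\tilde e$ such that $Q(\vartheta_1r,\delta/2,\tilde e)\subset Q(r,\delta,e)$ and $u$ has slope at most $\delta/2$ in $Q(\vartheta_1r,\delta/2,\tilde e)$.
\end{lemma}

\begin{proof}
Let $r=1$ and $e=e_n$. We fix $\vartheta\le\frac1{16}$ below, and the constants $C$ do not depend on it. Call $t$ \emph{relevant} if $\partial E_t$ meets $Q'=Q(\vartheta,\delta,e_n)$. For relevant $t$, the slope bound shows that the part of $E_t$ above $B'_{3/4}$ is the epigraph of a $\delta$-Lipschitz function $h_t$. Moreover, $|h_t(0)|\le2\vartheta\delta$ and $|h_t|\le7\delta/8$.

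Let $\tilde h_t$ be harmonic in $B'_{1/2}$ with the same boundary values as $h_t$. Using its epigraph in \eqref{wmin} gives
\[
\int_{B'_{1/2}}\sqrt{1+|\nabla h_t|^2}\le(1+\mu)\int_{B'_{1/2}}\sqrt{1+|\nabla\tilde h_t|^2}.
\]
Since $1+s/2-s^2/8\le\sqrt{1+s}\le1+s/2$ for $s\ge0$, we infer that
\[
\int_{B'_{1/2}}|\nabla(h_t-\tilde h_t)|^2=\int_{B'_{1/2}}|\nabla h_t|^2-|\nabla\tilde h_t|^2\le C(\mu+\delta^4)\le C\delta^2(K_1^{-1}+\delta_1^2).
\]
In $B'_{1/4}$ we have $|\nabla\tilde h_t|+|D^2\tilde h_t|\le C\delta$. So $(h_t-\tilde h_t)/\delta$ is uniformly Lipschitz there, and it is small in $L^2$ by Poincar\'e's inequality. Choosing $K_1$ large and $\delta_1$ small in terms of $\vartheta$, we obtain $|h_t-\tilde h_t|\le\vartheta^2\delta$ in $B'_{1/4}$.

If $t_1<t_2$ are relevant, then $\tilde h_{t_2}-\tilde h_{t_1}$ is nonnegative and harmonic, and its value at $0$ is at most $6\vartheta\delta$. Its gradient at $0$ is therefore at most $C\vartheta\delta$. Hence there is a single $b\in\R^{n-1}$ such that
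\begin{equation}\label{flat}
|h_t(x')-h_t(0)-b\cdot x'|\le C\vartheta^2\delta\qquad\text{for }|x'|\le\vartheta\text{ and all relevant }t .
\end{equation}
We take $b=0$ if no $t$ is relevant. Since $h_t$ is $\delta$-Lipschitz, $|b|\le2\delta$ for small $\vartheta$.

Put $\tilde e=(-b,1)/\sqrt{1+|b|^2}$ and $\tilde Q=Q(\vartheta/4,\delta/2,\tilde e)$. Then $\tilde Q\subset Q'$. If $x,y\in\tilde Q$ and $u(y)>u(x)$, then every $t\in(u(x),u(y))$ is relevant, and \eqref{flat} gives $(x-y)\cdot\tilde e\le C\vartheta^2\delta$. We fix $\vartheta$ so small that $C\vartheta^2\delta<\eps_*\cdot\frac\delta2\cdot\frac\vartheta4$. The angle between $\nabla u$ and $\tilde e$ is at most $3\delta$. For small $\delta_1$, the slope of $u$ in $\tilde Q$ is thus at most $4\delta=8\cdot\frac\delta2$. Finally, $M^{p-1}\le(\delta/2)^2$. The second part of Lemma~\ref{cone} proves the assertion with $\vartheta_1=\vartheta/8$.
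\end{proof}

\section{H\"older estimates}\label{sec:holder}

\subsection{The homogeneous problem}

\begin{theorem}\label{hom}
There are $\alpha_0\in(0,1]$ and $C$, depending only on $n$ and $p$, such that every homogeneous solution in $B_R$ satisfies
\[
|\nabla u(x)-\nabla u(0)|\le C\big(1+\|\nabla u\|_{L^\infty(B_R)}\big)(|x|/R)^{\alpha_0}\qquad\text{for all }x\in B_R .
\]
\end{theorem}

\begin{proof}
Let $R=1$. Let $\eps'$ be given by Lemma~\ref{rigid} for $\eps=\eps_{\delta_1}\delta_1/2$, and put
\[
M_*=\min\{\eps',\delta_1^{2/(p-1)}\},\qquad c_1=\eps'^2/4 .
\]
We construct a finite or infinite sequence of states $(r_k,\delta^{(k)},M_k,e^{(k)})$ such that $|\nabla u|\le M_k$ in $Q(r_k,\delta^{(k)},e^{(k)})$. The first state is $(\frac12,1,M_0,e_n)$ with $M_0=1+\|\nabla u\|_{L^\infty(B_1)}$. Every state $(r,\delta,M,e)$ with $\delta\ne1$ will also satisfy
\begin{equation}\label{inv}
\delta\le\delta_1,\qquad M^{p-1}\le\delta^2,\qquad u\text{ has slope at most }\delta\text{ in }Q(r,\delta,e).
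\end{equation}
The successor of a state $(r,\delta,M,e)$ is defined as follows.

\emph{Case 1: $\delta=1$ and $M>M_*$.} Condition \eqref{intr} holds with $K=K(n,p)$. If Theorem~\ref{alt}(b) holds, we stop. Otherwise we pass to $(r/2,1,(1-c)M,e)$.

\emph{Case 2: $\delta=1$ and $M\le M_*$.} Let $s=\eps'r/4$. If $|\nabla u|\le(1-c_1)M$ in $B_s$, we pass to $(s/2,1,(1-c_1)M,e)$. Otherwise, pick $x_1\in B_s$ with $|\nabla u(x_1)|>(1-c_1)M$, and let $\tilde e$ be the direction of $\nabla u(x_1)$. Apply Lemma~\ref{nearmax} in $B_s(x_1)$. On the portion of level set that it provides, $|\tau-\tilde e|^2<4c_1=\eps'^2$. So Lemma~\ref{rigid}(ii) applies in $B_{s/\eps'}(x_1)\subset B_r$. It shows that $u(y)\le u(x)$ for all $x,y\in B_s\subset B_{2s}(x_1)$ with $(x-y)\cdot\tilde e\ge\eps s$. This gives \eqref{epsmon} in $Q(s/2,\delta_1,\tilde e)$. By Lemma~\ref{cone}, the state $(s/4,\delta_1,M,\tilde e)$ satisfies \eqref{inv}, and we pass to it.

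\emph{Case 3: $\delta\le\delta_1$ and $K_1M^{p-1}\le\delta^2$.} By Lemma~\ref{tilt}, we may pass to $(\vartheta_1r,\delta/2,M,\tilde e)$.

\emph{Case 4: $\delta\le\delta_1$ and $M^{p-1}\le\delta^2<K_1M^{p-1}$.} Again \eqref{intr} holds with $K=K(n,p)$, and $|(\nabla u)^\perp|\le\delta M$ by \eqref{inv}. If Theorem~\ref{alt}(b) holds, we stop. Otherwise we pass to $(r/2,\delta,(1-c)M,e)$.

Each step preserves \eqref{inv}. There are $c_2,\vartheta_2\in(0,1)$, depending only on $n$ and $p$, such that the numbers $\varrho_k=\delta^{(k)}r_k$ satisfy
\[
\vartheta_2\varrho_k\le\varrho_{k+1}\le\varrho_k/2,\qquad\delta^{(k)}M_k\le(1-c_2)^kM_0 .
\]
If $\delta^{(k)}\neq1$, then $M_k^{(p+1)/2}\le\delta^{(k)}M_k$ by \eqref{inv}. Since $M_0\ge1$, it follows in all cases that $M_k\le(1-c_2)^{2k/(p+1)}M_0$. Hence, for a suitable $\alpha_0\in(0,1]$,
\[
\sup_{B_{\varrho_k}}|\nabla u|\le M_k\le CM_0\varrho_k^{\alpha_0}.
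\]
This proves the estimate for $|x|\ge\varrho_0$ and for $\varrho_{k+1}\le|x|<\varrho_k$, and so for all $x$ if the sequence is infinite. If it stops at index $k$, the same bound covers $\vartheta\varrho_k\le|x|<\varrho_k$, with $\vartheta$ from Theorem~\ref{alt}. For $|x|<\vartheta\varrho_k$, alternative (b) gives
\[
|\nabla u(x)-\nabla u(0)|\le CM_k|x|/\varrho_k\le CM_0|x|^{\alpha_0}.\qedhere
\]
\end{proof}

\subsection{Source terms and the boundary}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $x_0$ range over a compact subset of $\Omega$, or over $\overline\Omega$ if (A3) holds, and let $R$ be small. In this proof, $C$ may depend on the data and on $\|u\|_{W^{1,p}}$. Put
\[
\Omega_R=\Omega\cap B_R(x_0),\qquad N(R)=1+R^{-n}\int_{\Omega_R}|\nabla u|^p,\qquad b=(1-n/q)\min\{1,p/2\}.
\]
We claim that there is a vector field $V$ on $\Omega_{R/20}$ such that
\begin{equation}\label{comp}
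\begin{gathered}
|V|^p\le CN(R),\qquad|V(x)-V(x_0)|^p\le CN(R)\Big(\frac{|x-x_0|}R\Big)^{\alpha_0p},\\
\int_{\Omega_{R/20}}|\nabla u-V|^p\le CR^{n+b}N(R).
\end{gathered}
\end{equation}

First suppose that $B=B_{R/10}(x_0)\subset\Omega$. Let $v$ be the homogeneous solution in $B$ with the boundary values of $u$, and let $V=\nabla v$. By minimality, $\int_BF(\nabla v)\le CR^nN(R)$. The first two bounds follow from \eqref{lip} and Theorem~\ref{hom}. The minimality of $u$ and Sobolev's inequality give
\[
\int_BF(\nabla u)-F(\nabla v)\le\int_Bf(u-v)\le C\|f\|_{L^n(B)}\|\nabla(u-v)\|_{L^1(B)}\le CR^{n+1-n/q}N(R).
\]
The third bound follows from \eqref{convex} for the solution $v$, together with H\"older's inequality if $p<2$.

Otherwise (A3) holds, and there is a boundary point within distance $R/10$ of $x_0$. Take it as the origin, with $\Omega=\{x_n>\psi(x')\}$ nearby and $\nabla\psi(0)=0$. The map $\mathcal T(y)=(y',y_n+\psi(y'))$ sends the upper half ball $B^+=B_{3R/4}\cap\{y_n>0\}$ into $\Omega_R$. It satisfies $\det D\mathcal T=1$ and $|D\mathcal T-I|\le CR$. The function $\tilde u=u\circ\mathcal T$ minimizes the pulled-back energy in $B^+$. Its integrand $F(D\mathcal T^{-\mathsf T}\xi)$ differs from $F(\xi)$ by at most $CRF(\xi)$.

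Extend $\tilde u$ as an odd function of $y_n$, and let $v$ be the homogeneous solution in $B_{3R/4}$ with these boundary values. By uniqueness $v$ is odd, so $v-\tilde u\in W_0^{1,p}(B^+)$. As before,
\[
\int_{B^+}F(\nabla\tilde u)-F(\nabla v)\le CR^{n+1-n/q}N(R).
\]
The same argument now gives \eqref{comp} with $V=(\nabla v)\circ\mathcal T^{-1}$.

For $\vartheta\le\frac1{20}$, \eqref{comp} implies $N(\vartheta R)\le C(1+\vartheta^{-n}R^b)N(R)$. Given $\eps>0$, choose $\vartheta$ with $2C\le\vartheta^{-\eps}$, and iterate over radii with $R^b\le\vartheta^n$. This gives $N(R)\le C_\eps R^{-\eps}$. Using \eqref{comp} once more, we obtain for $r\le R/20$
\[
r^{-n}\int_{\Omega_r}|\nabla u-V(x_0)|^p\le C_\eps R^{-\eps}\big[(r/R)^{\alpha_0p}+(R/r)^nR^b\big].
\]
Let $k=b/(n+\alpha_0p)$, $r=R^{1+k}$ and $\eps=k\alpha_0p/2$. The right-hand side is then at most $Cr^{\alpha p}$ with $\alpha=k\alpha_0/(2+2k)$. Campanato's characterization of H\"older spaces completes the proof.
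\end{proof}

\subsection{Yield surfaces}

\begin{proof}[Proof of Theorem~\ref{yield}]
It suffices to treat $E_t$, since $-u$ solves \eqref{VI} with $-f$. By Theorem~\ref{main}, the weight $a$ in \eqref{wmin} is locally H\"older continuous with exponent $\alpha'=\alpha\min\{1,p-1\}$. On small balls $B_r(x)$, comparison with $E_t\setminus B_r(x)$ gives $\Per(E_t,B_r(x))\le Cr^{n-1}$, and $\int_{B_r(x)}|f|\le Cr^{n-n/q}$. So \eqref{wmin} implies, locally in $\Omega$,
\[
\Per(E_t,B_r(x))\le\Per(E,B_r(x))+Cr^{n-1+2\beta},\qquad2\beta=\min\{\alpha',1-n/q\},
\]
whenever $E\triangle E_t\Subset B_r(x)$. By Tamanini's theorem \cite{Tam}, the support of the perimeter measure of such a set is a $C^{1,\beta}$ hypersurface outside a relatively closed set. This set is empty for $n\le7$ and has dimension at most $n-8$ otherwise.

The estimates \eqref{dens} remain valid on small balls. Indeed, for $G\subset B_r(x)$ the volume term is at most $\|f\|_{L^n(B_r(x))}|G|^{(n-1)/n}$, and it is absorbed by the isoperimetric inequality. Hence the support of the perimeter measure coincides with $\Omega\cap\partial E_t$.
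\end{proof}

\begin{remark}
On an annulus containing the unit sphere, the radial function with derivative
\[
u'(r)=(r^{1-n}-1)_+^{1/(p-1)}
\]
is a homogeneous solution, with $\sigma=x/|x|^n$. So solutions need not be of class $C^2$ when $p=2$. For $p>2$, the exponent in Theorem~\ref{main} cannot exceed $1/(p-1)$. Our proof does not determine the optimal exponent. It also relies on $u$ being scalar, so it does not cover the full Stokes--Bingham system.
\end{remark}

\begin{thebibliography}{99}\small
\bibitem{BM} L.~Beck and G.~Mingione. Lipschitz bounds and nonuniform ellipticity. \emph{Comm. Pure Appl. Math.}, 73:944--1034, 2020.
\bibitem{BDM} E.~Bombieri, E.~De Giorgi, and M.~Miranda. Una maggiorazione a priori relativa alle ipersuperfici minimali non parametriche. \emph{Arch. Rational Mech. Anal.}, 32:255--267, 1969.
\bibitem{BG} E.~Bombieri and E.~Giusti. Harnack's inequality for elliptic differential equations on minimal surfaces. \emph{Invent. Math.}, 15:24--46, 1972.
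\bibitem{Brezis} H.~Brezis. Monotonicity methods in Hilbert spaces and some applications to nonlinear partial differential equations. In \emph{Contributions to Nonlinear Functional Analysis}, pages 101--156. Academic Press, 1971.
\bibitem{Caf} L.~A. Caffarelli. A Harnack inequality approach to the regularity of free boundaries. II. Flat free boundaries are Lipschitz. \emph{Comm. Pure Appl. Math.}, 42:55--78, 1989.
\bibitem{CMP} P.~Cardaliaguet, S.~Mu\~noz, and A.~Porretta. Free boundary regularity and support propagation in mean field games and optimal transport. \emph{J. Math. Pures Appl.}, 190, 2024.
\bibitem{CF} M.~Colombo and A.~Figalli. Regularity results for very degenerate elliptic equations. \emph{J. Math. Pures Appl.}, 101:94--117, 2014.
\bibitem{DLR} J.~C. De los Reyes. Optimal control of a class of variational inequalities of the second kind. \emph{SIAM J. Control Optim.}, 49:1629--1658, 2011.
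\bibitem{DiB} E.~DiBenedetto. \emph{Degenerate Parabolic Equations}. Springer, 1993.
\bibitem{DL} G.~Duvaut and J.-L. Lions. \emph{Inequalities in Mechanics and Physics}. Springer, 1976.
\bibitem{FS} M.~Fuchs and G.~Seregin. \emph{Variational Methods for Problems from Plasticity Theory and for Generalized Newtonian Fluids}. Lecture Notes in Math. 1749, Springer, 2000.
\bibitem{GT} Y.~Giga and S.~Tsubouchi. Continuity of derivatives of a convex solution to a perturbed one-Laplace equation by $p$-Laplacian. \emph{Arch. Ration. Mech. Anal.}, 244:253--292, 2022.
\bibitem{Giusti} E.~Giusti. \emph{Minimal Surfaces and Functions of Bounded Variation}. Birkh\"auser, 1984.
\bibitem{Giusti2} E.~Giusti. \emph{Direct Methods in the Calculus of Variations}. World Scientific, 2003.
\bibitem{HL} Q.~Han and F.~Lin. \emph{Elliptic Partial Differential Equations}. AMS, second edition, 2011.
\bibitem{IJS} C.~Imbert, T.~Jin, and L.~Silvestre. H\"older gradient estimates for a class of singular or degenerate parabolic equations. \emph{Adv. Nonlinear Anal.}, 8:845--867, 2019.
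\bibitem{IL} H.~Ishii and P.-L. Lions. Viscosity solutions of fully nonlinear second-order elliptic partial differential equations. \emph{J. Differential Equations}, 83:26--78, 1990.
\bibitem{LU} O.~A. Ladyzhenskaya and N.~N. Ural'tseva. Local estimates for gradients of solutions of non-uniformly elliptic and parabolic equations. \emph{Comm. Pure Appl. Math.}, 23:677--703, 1970.
\bibitem{LWY} A.~Laurain, M.~Winckler, and I.~Yousept. Shape optimization for superconductors governed by $\mathbf H(\mathbf{curl})$-elliptic variational inequalities. arXiv:2006.09903, 2020.
\bibitem{Maggi} F.~Maggi. \emph{Sets of Finite Perimeter and Geometric Variational Problems}. Cambridge University Press, 2012.
\bibitem{MS} J.~H. Michael and L.~M. Simon. Sobolev and mean-value inequalities on generalized submanifolds of $\R^n$. \emph{Comm. Pure Appl. Math.}, 26:361--379, 1973.
\bibitem{MM} P.~P. Mosolov and V.~P. Miasnikov. Variational methods in the theory of the fluidity of a viscous-plastic medium. \emph{J. Appl. Math. Mech.}, 29:545--577, 1965.
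\bibitem{Savin} O.~Savin. Small perturbation solutions for elliptic equations. \emph{Comm. Partial Differential Equations}, 32:557--578, 2007.
\bibitem{Spohn} H.~Spohn. Surface dynamics below the roughening transition. \emph{J. Phys. I France}, 3:69--81, 1993.
\bibitem{Tam} I.~Tamanini. \emph{Regularity Results for Almost Minimal Oriented Hypersurfaces in $\R^n$}. Quaderni del Dipartimento di Matematica dell'Universit\`a di Lecce, 1984.
\bibitem{Ts1} S.~Tsubouchi. Local Lipschitz bounds for solutions to certain singular elliptic equations involving the one-Laplacian. \emph{Calc. Var. Partial Differential Equations}, 60, 2021.
\bibitem{Ts2} S.~Tsubouchi. Continuous differentiability of a weak solution to very singular elliptic equations involving anisotropic diffusivity. \emph{Adv. Calc. Var.}, 17, 2024.
\bibitem{Ts3} S.~Tsubouchi. A weak solution to a perturbed one-Laplace system by $p$-Laplacian is continuously differentiable. \emph{Math. Ann.}, 388, 2024.
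\end{thebibliography}

\end{document}
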